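\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ord}{ord}

\title{An Edelstein-Kelly type theorem in every degree:\\ the exact threshold and the optimal growth of the rank}
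\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Peleg and Shpilka proved that three sets of quadratic forms satisfying the Edelstein-Kelly condition span a space of bounded dimension. We determine what happens for forms of degree at most $d$. Let $D$ be the total degree of the two smaller sets. If $D\ge d$ then the dimension is $2^{O(d)}$, and if $D\ge(1+\Omega(1))d$ then the transcendence degree is $O(d)$. Both bounds are optimal up to the implied constants. If some form has degree larger than $D$ then no bound exists. In particular, Gupta's conjecture for three sets is false as stated, already for cubics. We show that this failure has a single source: modulo the product of the forms in the two smaller sets, the dimension is always $2^{O(d)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The polynomial identity testing problem (PIT) is to decide whether a given arithmetic circuit computes zero. For circuits of small depth with few multiplication gates, a successful way to derandomize it is to prove a \emph{rank bound}: the polynomials feeding the gates of an identity must lie in a space of small dimension. Such bounds come from theorems of Sylvester-Gallai type. This paper studies the theorem that corresponds to depth-$4$ circuits with three multiplication gates and bottom degree $d$.

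\paragraph{Known results:}
Dvir and Shpilka \cite{DS07} and Kayal and Saraf \cite{KS09} related depth-$3$ identities to the Sylvester-Gallai theorem and to its colored version, due to Edelstein and Kelly \cite{EK66}. Beecken, Mittmann and Saxena \cite{BMS13} and Gupta \cite{Gup14} proposed nonlinear analogs for depth $4$. The uncolored statements were proved for quadratics in \cite{Shp19,PS20} and for every degree in \cite{OS24,GOS25a}. Polynomial time PIT was obtained for three gates and quadratic factors in \cite{PS21}, for three gates and factors of constant degree in \cite{GOS25b}, and for a constant number of gates and quadratic factors in \cite{GOSSS26}.

\paragraph{Edelstein-Kelly type theorems and PIT:}
If three products sum to zero, then every common zero of two of them is a zero of the third. This suggests the following definition.

\begin{definition}
An \emph{EK configuration} is a triple $(\cT_1,\cT_2,\cT_3)$ of disjoint, nonempty, finite sets of irreducible forms in $\C[x_1,\ldots,x_n]$ such that no two of the forms are proportional and, whenever two forms from different sets vanish at a point, some form of the third set vanishes there too.

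We denote by $\Phi_i$ the product of the forms in $\cT_i$ and put $D_i=\deg\Phi_i$. The sets are always numbered so that $D_1\ge D_2\ge D_3$. We write
\[\cT=\cT_1\cup\cT_2\cup\cT_3,\qquad D=D_2+D_3 .\]
\end{definition}

The case $k=3$ of Conjecture~1 in \cite{Gup14} asserts that $\trdeg\cT$ is bounded in terms of the maximal degree of the forms. Peleg and Shpilka proved this for quadratics, even for the linear dimension.

\begin{theorem}[\cite{PS21}]\label{thm:PS}
Consider three nonempty finite sets of irreducible quadratic forms and squares of linear forms, no two of them proportional, that satisfy the vanishing condition above. Then the dimension of their span is at most an absolute constant.
\end{theorem}

The closest later work is that of Garg, Oliveira and Sengupta \cite{GOS25b}. Their main theorem states that $\dim\spn\cT\le\lambda(d)$ for every EK configuration of degree at most $d$. The function $\lambda$ is constructed by induction on $d$, and the statement gives no rate of growth. As we shall see, for $d\geq3$ the statement also needs an additional hypothesis.

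\subsection{Our results}

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that every EK configuration of forms of degree at most $d$ satisfies the following.
\begin{enumerate}
\item[(i)] $\trdeg(\cT_2\cup\cT_3)\le Kd$.
\item[(ii)] The image of $\spn\cT$ modulo the ideal $\langle\Phi_2\Phi_3\rangle$ has dimension at most $K^d$.
\item[(iii)] If $D\ge d$ then
\[\dim\spn\cT\le K^d\qquad\text{and}\qquad \trdeg\cT\le Kd\cdot\frac{D}{D-d+1}.\]
\end{enumerate}
\end{theorem}

\begin{remark}
Since $D\ge2$, the hypothesis of (iii) always holds for $d=2$. Theorem~\ref{thm:PS} follows: replace each square by its linear factor, and note that the squares of the elements of an $s$-dimensional space span at most $s^2$ dimensions.
\end{remark}

The hypothesis $D\ge d$ is exactly the right one, and both bounds have the optimal order.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
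\item[(a)] Suppose that an EK configuration contains a form of degree $d>D$. Then any number of algebraically independent forms of degree $d$ can be added to $\cT_1$ so that the result is an EK configuration.
\item[(b)] For every $d\ge3$ there is an EK configuration of degree $d$ with $D\ge d$ and $\dim\spn\cT\ge2^{d-1}/d$.
\item[(c)] For every $d$ there is an EK configuration of degree $d$ with $D=2d$ and $\trdeg(\cT_2\cup\cT_3)=2d$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The form in question, $f$, lies in $\cT_1$. Add the forms $f+\Phi_2\Phi_3\,t_k^{d-D}$, where $t_1,t_2,\ldots$ are new variables. They are algebraically independent, and they are irreducible by Eisenstein's criterion at the prime $f$. Each is congruent to $f$ modulo every member of $\cT_2\cup\cT_3$, so the vanishing condition is preserved.

(b) Let $a=\lceil d/2\rceil$, $\cT_2=\{x_1,\ldots,x_a\}$ and $\cT_3=\{y_1,\ldots,y_a\}$. Let $\cT_1$ consist of the binomials $M-y_1\cdots y_{a-1}y_a^{d-a+1}$, where $M$ runs over the monomials of degree $d$ in the $x_i$ that are divisible by $x_1\cdots x_a$. Each binomial is linear in $y_1$ with coprime coefficients, and hence irreducible. The vanishing condition is immediate. The binomials are linearly independent, and there are $\binom{d-1}{a-1}\ge2^{d-1}/d$ of them.

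(c) Use the same construction with $a=d$.
\end{proof}

\begin{remark}
The smallest instance of (a) is
\[\cT_1=\{x^3+y^3+xy\,t_k : 1\le k\le s\},\qquad \cT_2=\{x\},\qquad\cT_3=\{y\}.\]
Any two forms from different sets generate an ideal with radical $\langle x,y\rangle$, yet $\trdeg\cT=s+2$. This contradicts Conjecture~1 of \cite{Gup14} for three sets of degree at most $3$, and the main theorem of \cite{GOS25b} as it is stated in the cited version. The example does not come from an identity, so it does not contradict the rank bound for identities or the PIT result of \cite{GOS25b}.
\end{remark}

\subsection{Proof outline}

We do not classify ideals generated by two forms, as \cite{PS21} does, and we do not induct on the degree, as \cite{GOS25b} does. The goal is to show that along many of the hypersurfaces, the gradients of the forms of the other two colors have rank $O(d)$. Theorem~\ref{thm:main} follows quickly from this.

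We restrict the configuration to a general plane and split every form into its \emph{roots} with respect to one variable. Each root has a velocity vector, which records how it moves with the plane. The velocities of three concurrent roots, or of two tangent roots, are linearly dependent at the common point. If a typical root has many more than $d$ such incidences, we build from these dependencies a sheaf with large second Chern character. Bogomolov's inequality then yields a subsheaf of bounded rank that contains the velocities of a constant fraction of the roots. Repeating this a bounded number of times, we either capture almost all the roots under consideration or are left with few incidences. In both cases a degree count along a root gives the rank bound. The Hodge index theorem supplies the counting estimates, including those needed when the three sets have very different sizes.

Several ingredients have precedents. Chern class inequalities entered the subject with Kelly's theorem \cite{Kel86}. Our sheaf is modeled on the parabolic bundles that Panov \cite{Pan09} and de Borbon and Panov \cite{dBP26} attach to hyperplane arrangements. We realize it on a finite cover, as is usual for orbibundles (see \cite{Miy08}). Lemma~\ref{lem:local} is a form of Zariski's discriminant criterion for equisingularity \cite{Zar65}. Our use of invariant roots and logarithmic derivatives is in the spirit of Darboux and Jouanolou \cite{Jou79}.

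\subsection{Conclusions and future research}

For $D\ge d$ the largest possible linear dimension is $2^{\Theta(d)}$. We do not determine the base of the exponential, and our constant $K$ is enormous. For the transcendence degree, our bound has the optimal order when $D\geq(1+\Omega(1))d$, but it weakens to $O(d^2)$ at $D=d$. We do not know whether $O(d)$ holds there as well.

\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:plane} develops the geometry of a plane section. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, except for one lemma whose proof is given in Section~\ref{sec:missing}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

All constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We write $a_+=\max(a,0)$. The forms in $\cT_i$ have \emph{color} $i$. For $B\in\cT$, we denote by $\rho(B)$ the rank, at a general point of $\{B=0\}$, of the Jacobian matrix of all the forms whose color differs from that of $B$.

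\subsection{Facts from algebra}

\begin{claim}\label{cla:dim}
Let $W$ be $\C^n$ or an irreducible hypersurface in $\C^n$. If the restrictions to $W$ of finitely many polynomials of degree at most $d$ have transcendence degree $r$, then they span a space of dimension at most $\binom{r+1+d}{d}\le2^{r+d+1}$.
\end{claim}

\begin{proof}
Let $\varphi$ be the map on $W$ given by the polynomials. Take a smooth point of $W$ at which $d\varphi$ has rank $r$. Through it choose an affine subspace $\Lambda$ of dimension at most $r+1$, transversal to $W$, such that $d\varphi$ still has rank $r$ on $\Lambda\cap W$. Then $\varphi(\Lambda\cap W)$ is Zariski dense in $\varphi(W)$. So a linear combination of the polynomials that vanishes on $\Lambda$ vanishes on $W$.
\end{proof}

\begin{claim}\label{cla:drop}
Let $f_1,\ldots,f_r$ be algebraically independent. Let $B_1,B_2,\ldots$ be nonproportional irreducible polynomials such that the Jacobian matrix of the $f_k$ has rank at most $r_0$ on each $\{B_l=0\}$. Then $(r-r_0)\sum_l\deg B_l\le\sum_k(\deg f_k-1)$.
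\end{claim}

\begin{proof}
Take a nonzero $r\times r$ minor of the Jacobian matrix. If $r>r_0$, the Smith normal form over the local ring at $\langle B_l\rangle$ shows that $B_l^{r-r_0}$ divides this minor.
\end{proof}

\subsection{Facts about surfaces}

Let $X$ be a smooth complex projective surface and let $H$ be a class with $H^2>0$.

\begin{fact}[Hodge index theorem]
Let $P^2\ge0$ and $P\cdot H>0$. Let $\zeta,\zeta'$ be classes such that $\beta=\zeta\cdot H/P\cdot H$ and $\beta'=\zeta'\cdot H/P\cdot H$ are nonnegative. Then
\begin{align}
\beta^2P^2+\zeta^2&\le2\beta\,\zeta\cdot P,\label{eq:H1}\\
\zeta\cdot\zeta'&\le\beta\,\zeta'\cdot P+\beta'\zeta\cdot P+\sqrt{(2\beta\,\zeta\cdot P-\zeta^2)(2\beta'\zeta'\cdot P-\zeta'^2)}.\label{eq:H2}
\end{align}
If moreover $\zeta^2\ge0$ and $\zeta'^2\ge0$, then
\begin{equation}\label{eq:H3}
\zeta\cdot\zeta'\le2\beta\,\zeta'\cdot P+2\beta'\zeta\cdot P .
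\end{equation}
\end{fact}

Indeed, $\zeta-\beta P$ and $\zeta'-\beta'P$ lie in $H^\perp$, where the intersection form is negative definite. This gives \eqref{eq:H1}, the Cauchy-Schwarz inequality gives \eqref{eq:H2}, and the AM-GM inequality gives \eqref{eq:H3}.

\begin{fact}[Bogomolov's inequality]\label{fact:bog}
Let $L$ be nef with $L^2>0$, and define the degree of a sheaf as $c_1\cdot L$. A torsion-free sheaf $\cQ$ on $X$ has a unique Harder-Narasimhan filtration. If its factors have ranks $r_k$ and degrees $\delta_k$, then
\[2\ch_2(\cQ)\,L^2\le\sum_k\delta_k^2/r_k .\]
\end{fact}

The filtration for nef $L$, and the inequality $2rc_2\ge(r-1)c_1^2$ for a semistable torsion-free sheaf of rank $r$, can be found in \cite{GKP16}. The inequality says that $2\ch_2\le c_1^2/r$, and $c_1^2\,L^2\le(c_1\cdot L)^2$ by the Hodge index theorem.

\begin{fact}[Kawamata's covering lemma, {\cite[Theorem 1-1-1]{KMM87}}]\label{fact:kaw}
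Given a simple normal crossings divisor on $X$ and an integer $k\geq1$, there is a finite Galois cover of $X$ by a smooth projective surface on which the pullback of each component is divisible by $k$.
\end{fact}

We also use that a torsion-free quotient of a generically globally generated sheaf has effective determinant.

\section{A plane section of the configuration}\label{sec:plane}

Fix an EK configuration of degree at most $d$. By adding variables we may assume $n\ge4$.

\subsection{Roots and blocks}

Choose general linear coordinates $(x_0,x,y,z)$ with $z=(z_1,\ldots,z_{n-3})$. Let $\nabla$ be the gradient with respect to $z$; it takes values in $V=\C^{n-3}$. Let $\Phi=\Phi_1\Phi_2\Phi_3$, let $\Pi$ be the plane $\{z=0\}$, and let $o=(0:0:1)\in\Pi$. By Bertini's theorem, and by the standard description of a general projection of a plane curve, the following hold.
\begin{itemize}
\item After scaling, each form is monic in $y$. The plane curve $\{\Phi=0\}\cap\Pi$ is reduced.
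\item The line $\{z=0\}$ in the space $\PP^{n-2}$ with coordinates $(x_0,x,z)$ meets the reduced zero set of $\operatorname{Disc}_y\Phi$ transversally, at smooth points with $x_0\ne0$.
\item A line in $\Pi$ through $o$ is transversal to the plane curve except possibly at one point. That point is either an ordinary tangency, or a singular point whose tangent cone does not contain the line.
\item The rank $\rho(B)$ is attained at a general point of each component of $\{B=0\}\cap\Pi$.
\end{itemize}

Let $\Sigma\to\PP^1$ be the smooth projective curve whose function field is the splitting field of $\Phi(1,x,y,0)$ over $\C(x)$, and let $\gamma$ be the degree of this map. The \emph{roots} $y_i\in\C(\Sigma)$ are referred to by their indices. Each belongs to one form and inherits its color, so there are $D_k$ roots of color $k$. The \emph{velocity} of a root $i$ of $f$ is its derivative in $z$, namely
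\[g_i=-\frac{\nabla f}{\partial_yf}(1,x,y_i,0)\in V\otimes\C(\Sigma).\]

Let $v$ be a place of $\Sigma$ with $x(v)\neq\infty$. Choose a local parameter $u$ with $x-x(v)=u^e$, and put $\ell_{ij}=\ord_v(y_i-y_j)$. A \emph{block} of \emph{depth} $\ell\ge1$ over $v$ is an equivalence class, of size at least $2$, of the relation $\ell_{ij}\ge\ell$. Blocks with different $(v,\ell)$ are regarded as different. We write $b'\preceq b$ if $b'$ lies over the same place, contains $b$, and has depth at most that of $b$.

Call $v$ \emph{singular} if the line $x=x(v)$ passes through a singular point $p$ of the plane curve. In that case every root through $p$ satisfies $y_i-y(p)=O(u^e)$. Hence each of the $e$ blocks of depth at most $e$ consists of all the roots through $p$. We call these blocks \emph{shallow}, and the other blocks over $v$ \emph{deep}. A block over a nonsingular place comes from a tangency and consists of two roots of the same form. The EK condition will be used only in the following way:
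\begin{equation}\label{eq:EK}
\text{a block that contains two colors is deep or contains all three colors.}
\end{equation}

\begin{lemma}\label{lem:local}
Let $v$ be a singular place. All the $g_i$ are regular at $v$, and there is $\xi_v\in V$ such that for any two roots $i\ne j$ through $p$,
\begin{equation}\label{eq:local}
g_i-g_j=(\text{unit})\cdot u^{\ell_{ij}-e}\,\xi_v+O(u^{\ell_{ij}}).
\end{equation}
\end{lemma}

\begin{proof}
Near $(x(v),0)$ the zero set of the discriminant is a graph $x=a(z)$. Substitute $x=a(z)+s^k$ with $k$ sufficiently divisible. The roots of $\Phi(1,x,y,z)$ become single valued and bounded, hence holomorphic in $(s,z)$. The product of their differences is a unit times a power of $s$, so the same is true of each difference.

Put $\xi_v=\nabla a(0)$ and $y_i'=dy_i/dx$. The derivative of the $i$th root in $z$, at $z=0$ and with $s$ fixed, is $h_i=g_i+y_i'\xi_v$. Therefore $h_i$ and $(h_i-h_j)/(y_i-y_j)$ are regular at $v$. Finally, every $y_i'$ is regular at $v$, and $\ord_v(y_i'-y_j')=\ell_{ij}-e$ for two roots through $p$.
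\end{proof}

\subsection{Counting incidences}

Blow up $o\in\Pi$ and pull back the resulting ruled surface to $\Sigma$. Call this surface $X_0$, and let $H$ be the pullback of a line of $\Pi$. The graphs of the roots are sections of class $H$. The blocks are the points, including the infinitely near ones, at which these sections meet.

Let $X$ be obtained by blowing up all the blocks. Denote by $C_i\cong\Sigma$ the strict transform of the $i$th section, by $\Delta_b$ the irreducible exceptional curve of $b$, and by $E_b$ its total transform. The curves $C_i$ and $\Delta_b$ have simple normal crossings. If $i\in b$ and $b$ has depth $\ell$, then $\Delta_b$ is given by $u=0$ in the coordinates $(u,(y-y_i)/u^\ell)$.

\emph{All intersection numbers on $X$ and all degrees on $\Sigma$ are divided by $\gamma$.} For a function $\varphi$ on the blocks put
\[\int\varphi=\frac1\gamma\sum_b\varphi(b),\qquad E[\varphi]=\sum_b\varphi(b)E_b .\]
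Then $H^2=1$, $H\cdot E[\varphi]=0$ and $E[\varphi]\cdot E[\psi]=-\int\varphi\psi$. The coefficient of $\Delta_b$ in $E[\varphi]$ is $\sum_{b'\preceq b}\varphi(b')$. The divisor of poles of $g_i$ has degree at most $d-1$.

For a set $U$ of roots put $k_U(b)=|U\cap b|$ and $C_U=\sum_{i\in U}C_i\equiv|U|H-E[k_U]$. Any two roots lie in exactly $\gamma$ blocks. So for disjoint sets $U$ and $G$,
\[\int k_U(k_U-1)=|U|(|U|-1),\qquad\int k_Uk_G=|U||G|.\]
For a set $\cA$ of blocks, the class $\zeta_{U,\cA}=|U|H-E[k_U1_\cA]$ therefore satisfies
\begin{equation}\label{eq:zeta}
\zeta_{U,\cA}^2=|U|+\int_{b\notin\cA}k_U(k_U-1)-\int_{\cA}k_U .
\end{equation}
For an integer $N\ge1$ define
\[P_{G,N}=C_G+E[\min(k_G,N)]\equiv|G|H-E[(k_G-N)_+],\qquad P_G=P_{G,1}.\]
This effective divisor increases with $G$ and with $N$. It is nef. Indeed, its product with $C_i$ for $i\in G$ is at least $|G|-\int_{b\ni i}(k_G-1)=1$, and its product with $\Delta_b$ is nonnegative because $k\mapsto(k-N)_+$ is superadditive. Note that $P_G^2=|G|+\int(k_G-1)_+$.

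For disjoint $U$ and $G$, let
\[J(U,G)=\int_{k_G\ge1}k_U\]
count the incidences of $U$ with the blocks that meet $G$.

\begin{lemma}\label{lem:count}
Let $U,G$ be disjoint and nonempty, and let $\beta=|U|/|G|$ and $J=J(U,G)$. Then
\begin{equation}\label{eq:pairs}
\int_{k_G\le1}k_U(k_U-1)\le2\beta J+\int_{k_G\ge2}k_U\le(2\beta+1)J,
\end{equation}
and
\begin{equation}\label{eq:sym}
\max(P_G^2,\ P_U\cdot P_G)\le(1+1/\beta)^2J .
\end{equation}
\end{lemma}

\begin{proof}
With $\cA=\{k_G\ge2\}$ we have $\zeta_{U,\cA}\cdot P_G=J$. Now \eqref{eq:H1} and \eqref{eq:zeta} give both \eqref{eq:pairs} and $\beta^2P_G^2\le(2\beta+1)J$. Finally, $P_U\cdot P_G=\int_{k_U,k_G\ge1}(k_U+k_G-1)\le J+P_G^2$.
\end{proof}

\subsection{Invariant roots}

Let $F$ be a subspace of the $\C(X)$-vector space $V\otimes\C(X)$. Its Pl\"ucker coordinates define a linear system on $X$ without fixed components. Let $c$ be the class of this system, which is nef, and let $h=c\cdot H$. We can write $c=c_0-E[\nu]$, where $c_0$ comes from $X_0$ and $\nu(b)\ge0$ is the multiplicity of the system at the point $b$. If $\nu(b)=0$ then $F$ is a subbundle of the trivial bundle near that point, and $\nu$ vanishes on all $b'\succeq b$.

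Put
\[\tilde c=c_0-E[(\nu-1)_+],\qquad\chi_i=\tilde c\cdot C_i=c\cdot C_i+\int_{b\ni i,\ \nu\ge1}1,\qquad\cost(G)=\tilde c\cdot P_G .\]
We have $\tilde c^2\ge c^2\ge0$, $\chi_i\ge0$ and $\tilde c\cdot E_b\geq0$. So $\cost(G)$ increases with $G$, and
\begin{equation}\label{eq:cost}
\sum_{i\in G}\chi_i\le\cost(G)\le c\cdot P_{G,N}+\int_{k_G>N}k_G .
\end{equation}
The second inequality holds because $\nu(k-N)\le(\nu-1)_+(k-1)+k$ when $k>N$.

The restriction of $F$ to the generic point of $C_i$ extends to a subbundle $F_i\subset V\otimes\cO_\Sigma$. The quotient $V/F_i$ is globally generated and has degree at most $c\cdot C_i$.

\begin{definition}
A root $i$ is \emph{invariant} if $g_i$ is a rational section of $F_i$. A block is \emph{settled} if it contains two invariant roots, or if it is deep and contains an invariant root. We put $\sigma(U)=\int_{b\text{ settled}}k_U$.

A shallow block $b\ni i$ is \emph{exposed for $i$} if it contains all three colors and contains no invariant root, except possibly $i$ itself. We put $a_i=\int_{b\text{ exposed for }i}1$.
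\end{definition}

The next two proofs use the following observation. Let $v$ be a singular place, let $i$ be a root through $p$, and let $\lambda$ be the number of blocks $b\ni i$ over $v$ with $\nu(b)\ge1$. Then
\begin{equation}\label{eq:cong}
F_i\equiv F_j\pmod{u^{\ell_{ij}-\lambda}}\qquad\text{whenever }\ell_{ij}>\lambda .
\end{equation}
Indeed, after these $\lambda$ blocks are blown up, the two sections have contact $\ell_{ij}-\lambda$ at a point near which $F$ is a subbundle.

\begin{lemma}\label{lem:settled}
If $i$ is not invariant then $\sigma(\{i\})\le d+\chi_i$.
\end{lemma}

\begin{proof}
The image $\bar g_i$ of $g_i$ in $V/F_i$ spans a line subbundle of degree at most $c\cdot C_i$. So its divisor of zeros has degree at most $c\cdot C_i+d$. It suffices to show that over each singular place $v$, the number of settled blocks containing $i$ is at most $\ord_v\bar g_i+\lambda$.

We may assume that there is such a block. Let $j$ be an invariant root for which $\ell=\ell_{ij}$ is largest. The number in question is at most $\ell$, and it is $\ell-e$ if $j$ is the only invariant root through $p$. By \eqref{eq:local} and \eqref{eq:cong} we have $\ord_v\bar g_i\ge\ell-\max(\lambda,e)$.

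This is enough unless $\lambda<e$ and a second invariant root $j'$ passes through $p$. In that case $\lambda$ is the same for all roots through $p$. Applying \eqref{eq:local} and \eqref{eq:cong} to $j$ and $j'$ gives $\xi_v=O(u^{e-\lambda})$ modulo $F_j$. By \eqref{eq:cong} the same holds modulo $F_i$. Now \eqref{eq:local} gives $\ord_v\bar g_i\ge\ell-\lambda$.
\end{proof}

\begin{lemma}\label{lem:rank}
If $i$ is a root of $B$ then $\rho(B)\le\dim F+\chi_i+a_i+d+3$.
\end{lemma}

\begin{proof}
Let $\cQ$ be the quotient of $V\otimes\cO_\Sigma$ by the subbundle generically spanned by $F_i$ and $g_i$. Its degree is at most $c\cdot C_i+d-1$. For a form $f$ of another color, $\nabla f/f$ restricts to a rational section of $\cQ(-H)$ along the root $i$. It can have a pole only at a singular place $v$ whose shallow blocks contain $i$ and all three colors. Summing over the roots $j$ of $f$, we have
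\[\frac{\nabla f}{f}=-\sum_j\frac{g_j}{y_i-y_j}\equiv\sum_j\frac{g_i-g_j}{y_i-y_j}\pmod{g_i}.\]
By \eqref{eq:local}, all these sections become regular if we enlarge $\cQ$ at each such place by adjoining $u^{-e}\xi_v$. Call the enlarged bundle $\cQ'$.

The length of $\cQ'/\cQ$ at $v$ is at most $e$. If an invariant root $j\ne i$ passes through $p$, the length is also at most $\lambda$, because \eqref{eq:local} and \eqref{eq:cong} give $\xi_v=O(u^{e-\lambda})$ in $\cQ$. Hence $\deg\cQ'\le\chi_i+a_i+d-1$.

If $r$ of our sections are generically independent, they embed $\cO_\Sigma(H)^{r}$ in $\cQ'$. The cokernel is generically globally generated, so $r\le\deg\cQ'$. We lost at most $\dim F+1$ dimensions by passing to $\cQ$, and at most three by ignoring the derivatives in $x_0,x,y$.
\end{proof}

The last two lemmas of this section bound the incidences of non-invariant roots.

\begin{lemma}\label{lem:transfer}
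Let $U$ be a set of non-invariant roots. Let $G\neq\emptyset$ be disjoint from $U$, with $|U|\le|G|$ and $h\le|G|/16$. Then $\sigma(U)\le d|U|+3\cost(G)+J(U,G)/8$.
\end{lemma}

\begin{proof}
Put $\cA=\{k_G\ge2\}$, $\zeta=\zeta_{U,\cA}$, $\zeta'=c_0-E[(\nu-1)_+1_\cA]$ and $J=J(U,G)$. Then $\zeta\cdot P_G=J$, $\zeta^2\ge-J$, $\zeta'\cdot P_G=\cost(G)$ and $\zeta'^2\ge0$. By \eqref{eq:H2},
\[\sum_{i\in U}\chi_i\le\zeta\cdot\zeta'\le\cost(G)+\frac J{16}+\sqrt{\frac38J\cost(G)}\le3\cost(G)+\frac J8 .\]
Now apply Lemma~\ref{lem:settled}.
\end{proof}

\begin{lemma}\label{lem:peel}
Let $S$ be a set of invariant roots of one color, and let $U$ be the set of all non-invariant roots of the other two colors. If $|U|\le|S|/4$ then
\[\sum_{i\in S}a_i\le J(U,S)\le4\sigma(U).\]
\end{lemma}

\begin{proof}
A block that is exposed for $i\in S$ meets $U$, and it is not exposed for any other root of $S$. This gives the first inequality.

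Consider a block that meets both $S$ and $U$ and is not settled. It is shallow and has just one invariant root. So it has $k_S=1$, and $k_U\ge2$ by \eqref{eq:EK}. Blocks with $k_S\ge2$ are settled, so \eqref{eq:pairs} gives
\[J(U,S)\le\sigma(U)+\int_{k_S\le1}k_U(k_U-1)\le2\sigma(U)+J(U,S)/2.\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $m=D_2$, and let $R$ be the set of roots of colors $2$ and $3$. Thus $m\le|R|=D\le2m$. The theorem is a consequence of the next proposition.

\begin{proposition}\label{prop:main}
There is a subspace $F$ with $\dim F=O(1)$ such that $\chi_i+a_i=O(d)$ holds for $\Omega(m)$ roots of color $1$ and for $\Omega(m)$ roots in $R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) By Proposition~\ref{prop:main} and Lemma~\ref{lem:rank}, there are forms $B\in\cT_1$ of total degree $\Omega(m)$ with $\rho(B)=O(d)$. A transcendence basis chosen from $\cT_2\cup\cT_3$ has total degree at most $2m$. Claim~\ref{cla:drop} shows that its size is $O(d)$.

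(ii) There are at least $\min(D,2d)$ roots in $R$ that belong to forms with $\rho(B)=O(d)$. This is clear if the proposition provides $2d$ roots in $R$. Otherwise $m=O(d)$, and we apply Lemma~\ref{lem:rank} with $F=0$. Then every $i\in R$ has $\chi_i=0$, and $a_i\le|R|$ because each block exposed for $i$ contains another root of $R$.

So there is a set $\mathcal G\subset\cT_2\cup\cT_3$ of at most $2d$ forms, of total degree $D'\ge\min(D,2d)$, on which $\rho\le r_0=O(d)$. By Claim~\ref{cla:dim}, the restriction map
\[\spn\cT_1\longrightarrow\bigoplus_{B\in\mathcal G}\C[x_1,\ldots,x_n]/\langle B\rangle\]
has rank $2^{O(d)}$. Its kernel is zero if $D'\ge2d$. Otherwise $\mathcal G=\cT_2\cup\cT_3$, and the kernel lies in $\langle\Phi_2\Phi_3\rangle$. Finally, $\dim\spn(\cT_2\cup\cT_3)=2^{O(d)}$ by (i) and Claim~\ref{cla:dim}.

(iii) If $D\ge d$, the multiples of $\Phi_2\Phi_3$ of degree at most $d$ form a space of dimension at most one. So the first bound follows from (ii). For $r=\trdeg\cT_1$, Claim~\ref{cla:drop} gives $(r-r_0)D'\le r(d-1)$. Hence
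\[r\le\frac{r_0D'}{D'-d+1}\le r_0\max\Big(2,\frac D{D-d+1}\Big).\]
Together with (i), this is the second bound.
\end{proof}

The rest of this section proves Proposition~\ref{prop:main}.

\subsection{Constructing the subspace}

Let $Z$ consist of $m$ roots $i$ of color $1$ with the smallest values of $J(\{i\},R)$. Put $T=Z\cup R$, so that $|T|\leq3m$. Call a block \emph{rich} if $k_T\ge3$, or if it is deep and $k_T\ge2$. By \eqref{eq:EK}, every block that meets both $Z$ and $R$ is rich. For $G\subset T$ define
\[\Gamma_N(G)=\int_{b\text{ rich}}k_G\min(k_G,N).\]
This quantity increases with $G$ and with $N$, while $\Gamma_N(G)/N$ decreases to $0$ as $N$ grows. Moreover,
\begin{equation}\label{eq:JGamma}
J(G\cap Z,R)+J(G\cap R,Z)\le\Gamma_1(G).
\end{equation}
Given a subspace $F$, we denote by $Y$ the set of non-invariant roots in $T$, and we write $Y_Z=Y\cap Z$ and $Y_R=Y\cap R$. The following lemma is proved in Section~\ref{sec:missing}.

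\begin{lemma}\label{lem:step}
Let $K_0=10^6$. Let $F$ be a subspace with $Y\ne\emptyset$, let $N\geq1$ be an integer, and let $\Gamma=\Gamma_N(Y)$. Assume that
\[\max\big(d|Y|,\ c\cdot P_{Y,N},\ \sigma(Y)\big)\le\frac\Gamma{K_0N}\qquad\text{and}\qquad h\le\frac{|Y|}{K_0N}.\]
Then there is $F'\supset F$ with $\dim F'\le\dim F+K_0$ for which at least $|Y|/K_0$ roots of $Y$ are invariant, and whose class $c'$ satisfies $c'\cdot P_{Y,N}\le K_0\Gamma/N$ and $c'\cdot H\le|Y|/N$.
\end{lemma}

Call a set $G$ \emph{cheap} if $\cost(G)=O(dm)$. Subsets of a cheap set are cheap.

\begin{lemma}\label{lem:iterate}
There is a subspace $F$ with $\dim F=O(1)$ and $h\le m/320$, for which $Y$ is cheap and one of the following holds:
\[\text{\rm(I)}\quad|Y_R|<m/8\ \text{ and }\ |Y_Z|<m/300;\qquad\qquad\text{\rm(II)}\quad\Gamma_1(Y)=O(dm).\]
Furthermore, there are cheap sets $R^*\subset R$ and $Z^*\subset Z$ with $|R^*|\ge m/8$ and $|Z^*|=\Omega(m)$. If {\rm(I)} holds then $Z^*$ consists of invariant roots.
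\end{lemma}

\begin{proof}
We maintain a subspace $F$, a set $G$ with $Y\subset G\subset T$, an integer $N\ge1000$ and a number $\kappa\ge6dm$, such that
\begin{equation}\label{eq:state}
h\le3m/N,\qquad c\cdot P_{G,N}\le\kappa,\qquad\Gamma_N(G)\le N\kappa .
\end{equation}
We start with $F=0$, $G=T$, $N=\max(1000,3m)$ and $\kappa=6dm$. This is allowed because $\Gamma_N(T)\le2|T|^2$. In any such state, \eqref{eq:cost} gives $\cost(G)\le2\kappa$, and then Lemma~\ref{lem:settled} gives $\sigma(Y)\le3\kappa$.

\paragraph{The process:}
Let $M=900K_0$. Stop if (I) holds or if $\Gamma_{1000}(Y)\le1000M\kappa$. Otherwise $|Y|\ge m/300$, and there is a largest integer $N'\ge1000$ with $\Gamma_{N'}(Y)>N'M\kappa$. By maximality, $\Gamma_{N'}(Y)\le2N'M\kappa$. By \eqref{eq:state} and the monotonicity of $\Gamma_N/N$ we have $N'<N$. Then $N'M\kappa<\Gamma_N(G)\le N\kappa$, so $N'\le N/M$.

It follows that $h\le|Y|/(K_0N')$, and that each of $d|Y|$, $c\cdot P_{Y,N'}$ and $\sigma(Y)$ is at most $3\kappa\le\Gamma_{N'}(Y)/(K_0N')$. Apply Lemma~\ref{lem:step} with $N'$, and replace $(F,G,N,\kappa)$ by $(F',Y,N',2K_0M\kappa)$. This preserves \eqref{eq:state}.

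\paragraph{Analysis:}
Each round removes at least $m/(300K_0)$ roots from $Y$, so there are $O(1)$ rounds. At the end, therefore, $\kappa=O(dm)$, $\dim F=O(1)$, $h\le3m/1000$, the set $G$ is cheap, and (I) or (II) holds.

We claim that if $G$ contains $\Omega(m)$ roots of one of the sets $Z,R$, then the other set is cheap. Let $U$ be the intersection of $G$ with the first set, and let $U'$ be the other set. By \eqref{eq:JGamma} we have $J(U,U')\le N\kappa$, so $P_U\cdot P_{U'}=O(N\kappa)$ by \eqref{eq:sym}. Now \eqref{eq:H3} with $P=P_U$ gives
\[\cost(U')\le\frac{2h}{|U|}\,P_{U'}\cdot P_U+\frac{2|U'|}{|U|}\cost(U)=O(\kappa).\]

If $Z$ is cheap, we take $Z^*=Z\setminus Y$ when (I) holds and $Z^*=Z$ otherwise. If no round took place then $F=0$ and every set is cheap, so this rule applies and we take $R^*=R$.

Suppose that some round took place. Then $G$ is the set $Y$ before the last round, for which (I) failed. If $|G\cap R|\ge m/8$ we take $R^*=G\cap R$. If not, then $|G\cap Z|\ge m/300$, and by the claim we can take $R^*=R$. The set $G\setminus Y$ consists of $\Omega(m)$ invariant roots. If at least half of them lie in $Z$, we take those as $Z^*$. If not, then $Z$ is cheap by the claim, and the rule above applies.
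\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Take $F$ as in Lemma~\ref{lem:iterate}. By \eqref{eq:cost} and Markov's inequality, it suffices to find, in each of $Z$ and $R$, a cheap set of size $\Omega(m)$ on which $\sum a_i=O(dm)$.

Lemma~\ref{lem:settled} gives $\sigma(Y)=O(dm)$. Put $S=Z\setminus Y$. If (I) holds then $|S|\ge m/2$, and Lemma~\ref{lem:peel} gives
\begin{equation}\label{eq:S}
\sum_{i\in S}a_i\le J(Y_R,S)=O(dm).
\end{equation}

\paragraph{Roots of color $1$:}
We use $Z^*$. If (I) holds, we are done by \eqref{eq:S}. Suppose that (II) holds. A block exposed for a root of $Z$ is rich and meets $Y_R$. If it contains an invariant root then it is exposed for only one root, and otherwise all its roots from $Z$ lie in $Y$. In both cases it is exposed for at most $k_Y$ roots of $Z$. Hence $\sum_{i\in Z}a_i\le\Gamma_1(Y)=O(dm)$.

\paragraph{Roots in $R$:}
A block exposed for a root of $R$ has $k_R\ge2$, so $\sum_{i\in R}a_i\le2P_R^2$. Thus the set $R^*$ works whenever $P_R^2=O(dm)$. Let $\eta=10^{-7}$. We distinguish four cases, and in each we assume that the earlier ones fail.

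\medskip\noindent\textbf{Case (i): $|Y_R|\ge\eta m$.}
We use the cheap set $Y_R$. Let $G=S$ if (I) holds, and $G=Z$ otherwise. Then $|G|\ge m/2$, and $J(Y_R,G)=O(dm)$ by \eqref{eq:S} or \eqref{eq:JGamma}. A block exposed for a root of $Y_R$ has $k_{Y_R}\ge2$. So \eqref{eq:pairs} gives
\[\sum_{i\in Y_R}a_i\le J(Y_R,G)+\int_{k_G=0}k_{Y_R}(k_{Y_R}-1)=O(dm).\]

\medskip\noindent\textbf{Case (ii): $|Y_Z|\ge m/300$.}
Here (II) holds, so $J(Y_Z,R)=O(dm)$. By \eqref{eq:sym} we get $P_R^2=O(dm)$.

\medskip\noindent\textbf{Case (iii): at least $m/300$ non-invariant roots of color $1$ lie outside $Z$.}
Now (I) holds. Let $W$ consist of $\lceil m/300\rceil$ such roots, and let $J=J(W,R)$. We show that $J=O(dm)$, which gives $P_R^2=O(dm)$ by \eqref{eq:sym}.

The choice of $Z$ implies $J(S,R)\le300J$. So \eqref{eq:sym} gives $P_W\cdot P_R\le601^2J$ and $P_S\cdot P_R\le7500J$. Then \eqref{eq:H3} with $P=P_R$ gives $P_W\cdot P_S\le10^6J$.

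Let $\cA$ be the set of settled blocks, and let $\zeta=\zeta_{Y_R,\cA}$. We have $-\zeta^2\le\sigma(Y_R)=O(dm)$. Since $\cA$ contains all blocks with $k_S\ge2$, we also have $\zeta\cdot P_S=J(Y_R,S)=O(dm)$. As $|Y_R|/|S|\le2\eta$, inequality \eqref{eq:H2} with $P=P_S$ gives
\[\int_{b\notin\cA}k_{Y_R}k_W\le\zeta\cdot P_W\le J/5+O(dm)+O\big(\sqrt{dmJ}\big).\]
An unsettled block that meets both $W$ and $R$ also meets $Y_R$. Indeed, if it is deep then it has no invariant root, and if it is shallow then it has two roots of $R$ and at most one invariant root. Therefore $J\le\sigma(W)+\zeta\cdot P_W$. Lemma~\ref{lem:transfer} with $G=R^*$ gives $\sigma(W)\le O(dm)+J/8$. These inequalities together imply $J=O(dm)$.

\medskip\noindent\textbf{Case (iv): the remaining case.}
Let $S'$ be the larger color class of $R^*\setminus Y$. It is cheap and $|S'|\ge m/20$. Let $U$ be the set of all non-invariant roots of the other two colors. Then $|U|\le m/150+\eta m\le|S'|/4$. Lemmas~\ref{lem:peel} and~\ref{lem:transfer} give
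\[J(U,S')\le4\sigma(U)\le O(dm)+J(U,S')/2 .\]
Hence $\sum_{i\in S'}a_i\le J(U,S')=O(dm)$, and we use $S'$. \qed

\section{Missing proof from Section~\ref{sec:proof}}\label{sec:missing}

It remains to prove Lemma~\ref{lem:step}. Write $\varepsilon=1/N$, $k=k_Y$ and $P=P_{Y,N}$.

\paragraph{Step 1: the polarization.}
We have $P^2=|Y|+\int\big(k(k-1)-(k-N)_+^2\big)$. The integrand is at most $2k\min(k,N)$, so the rich blocks contribute at most $2\Gamma$. Every other block misses $Z$ or misses $R$. By \eqref{eq:pairs} and \eqref{eq:JGamma}, these blocks contribute at most $3J(Y_Z,R)+5J(Y_R,Z)\le5\Gamma$. Since $|Y|\le\Gamma$, we get
\begin{equation}\label{eq:P2}
C_Y\cdot P+N\,E[1]\cdot P=P^2\le8\Gamma .
\end{equation}
Let $\alpha=20000$ and $L=P+(\alpha\Gamma/|Y|)H$. This class is nef, and by the hypotheses of the lemma
\begin{equation}\label{eq:L}
L^2\ge2\alpha\Gamma,\qquad c\cdot L\le\varepsilon\Gamma .
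\end{equation}

\paragraph{Step 2: the sheaf.}
Order $T$ so that the invariant roots come first. For a block $b$ over a singular place, let $t(b)$ be the number of roots of $Y\cap b$ that differ from the first root of $T\cap b$. Put $t(b)=0$ for all other blocks. Define
\[w(b)=\frac{\min(t(b),N)+1}2\quad\text{if }t(b)\ge1,\qquad w(b)=1\quad\text{if }t(b)=0 .\]
Thus $\varepsilon w\le1$. Call a singular place \emph{active} if $t\ge1$ on its shallow blocks. Every block with $t\ge1$ lies over an active place. For each active place $v$ and each $j\in T$ put
\[\Xi_v=\varepsilon E[w\,1_{b\text{ shallow over }v}],\qquad\Theta_j=\varepsilon\big(C_j+E[w\,1_{b\ni j}]\big)\equiv\varepsilon\big(H+E[(w-1)1_{b\ni j}]\big).\]
Let $A_j$ be the pullback to $X$ of the divisor of poles of $g_j$. It has no component over a singular place.

By Fact~\ref{fact:kaw} there is a finite Galois cover $X'\to X$ on which all the curves $C_j$ and $\Delta_b$ become divisible by $2N$. We pull everything back to $X'$ without changing notation, and we further divide intersection numbers and $\ch_2$ by the degree of the cover. Let $\cQ_0$ be the image of $V\otimes\cO_{X'}$ in the constant sheaf $(V\otimes\C(X'))/F$. Then $c_1(\cQ_0)=c$. Inside the same constant sheaf define
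\[\cQ=\cQ_0+\sum_{v\text{ active}}\cO(\Xi_v)\,\xi_v+\sum_{j\in T}\cO(\Theta_j-A_j)\,g_j .\]
This sheaf is torsion-free, generically globally generated, and invariant under the Galois group.

\paragraph{Step 3: the second Chern character.}
We add the summands to $\cQ_0$ one at a time: first those of the places, and then those of the roots in the chosen order. Each step adds a sheaf $\cO(\Theta-A)s$, with $\Theta$ effective, to a sheaf that already contains $\cO(-A)s$. The quotient of the new sheaf by the old one is $\cO(\Theta-A)\otimes\cO/\mathcal I$ for an ideal $\mathcal I\supset\cO(-\Theta)$.

Let $\Theta'$ be the divisorial part of the scheme defined by $\mathcal I$, so $0\le\Theta'\le\Theta$. It is Galois invariant, and hence is the pullback of a $\mathbb Q$-divisor on $X$. The zero-dimensional part of the quotient only increases $\ch_2$. So the step increases $2\ch_2$ by at least
\begin{equation}\label{eq:incr}
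2(\Theta-A)\cdot\Theta'-\Theta'^2=\Theta^2-(\Theta-\Theta')^2-2A\cdot\Theta' .
\end{equation}
For a place $v$ we have $A=0$ and $\Theta-\Theta'$ is exceptional. So the increase is at least $\Xi_v^2$, which is $-\varepsilon^2$ times the integral of $w^2$ over the shallow blocks of $v$.

Now consider a root $j$. Call a block $b\ni j$ \emph{old} if it lies over an active place and contains an earlier root $i\in T$. If $b$ is old then so is every $b'\preceq b$.

\begin{claim}
If $b$ is old then $\Delta_b$ is not a component of $\Theta_j'$.
\end{claim}

\begin{proof}
Let $\ell$ be the depth of $b$. The divisors $\Theta_i$ and $\Theta_j$ have the same coefficient $q=\varepsilon\sum_{b'\preceq b}w(b')$ along $\Delta_b$. Let $q_0$ be the coefficient of $\Xi_v$. Since $\varepsilon w\le1$, we have $q\le\ell\le\ell_{ij}$ and $q-q_0\le(\ell-e)_+\le\ell_{ij}-e$. Work in the local ring $\cO$ of a component of the preimage of $\Delta_b$, where these fractional powers of $u$ make sense up to units. By \eqref{eq:local},
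\[u^{-q}g_j\in\cO\,u^{-q}g_i+\cO\,u^{-q_0}\xi_v+V\otimes\cO .\]
So the summand of $j$ adds nothing there.
\end{proof}

Suppose that $j$ is invariant. Then $g_j$ vanishes along $C_j$ as a section of $\cQ_0$, so $C_j$ is not a component of $\Theta_j'$. Thus $\Theta_j'=\varepsilon E[\varphi]$ for some function $\varphi$, and by the claim $\varphi=0$ on the old blocks. The increase \eqref{eq:incr} equals
\[\varepsilon^2\int\big(\varphi^2-2\varphi(w-1)1_{b\ni j}\big)\ \ge\ -\varepsilon^2\int_{b\ni j\text{ not old}}(w-1)^2 .\]

Suppose that $j\in Y$. Then $g_j$ does not vanish along $C_j$ in $\cQ_0$, so $C_j$ has coefficient $\varepsilon$ in $\Theta_j'$. Thus $\Theta_j-\Theta_j'=\varepsilon E[\varphi]$ for some $\varphi$, and by the claim $\varphi=w$ on the old blocks. Also $A_j\cdot\Theta_j'\le\varepsilon d$. So the increase is at least
\[\varepsilon^2\int_{b\text{ old}}(2w-1)-\varepsilon^2\int_{b\ni j\text{ not old}}(w-1)^2-2\varepsilon d .\]

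We now collect the coefficients of $\varepsilon^2$ block by block. A block with $t=0$ has $w=1$, so its contribution is nonnegative. A block with $t\ge1$ is old for all its roots in $T$ except the first. Write $\mu=\min(t,N)=2w-1$. Then
\begin{align*}
\text{a deep block contributes}\quad&t\mu-(w-1)^2\ \ge\ 3t\mu/4,\\
\text{a shallow block contributes}\quad&t\mu-(w-1)^2-w^2\ \ge\ (t\mu-1)/2 .
\end{align*}
All contributions are therefore nonnegative.

Consider a rich block that meets $Y$. It has $t\ge\max(1,k/2)$. It contributes at least $t\mu/4\ge k\min(k,N)/16$, unless it is shallow and $t=1$. In that exceptional case it has $k=1$ and at least two invariant roots, so it is settled. We conclude that
\[2\ch_2(\cQ)\ge2\ch_2(\cQ_0)+\frac{\varepsilon^2}{16}\big(\Gamma-\sigma(Y)\big)-2\varepsilon d|Y| .\]

The kernel of $V\otimes\cO_{X'}\to\cQ_0$ has second Chern character $-\ch_2(\cQ_0)$. Its Harder-Narasimhan factors have nonpositive degrees, with sum $-c\cdot L$. So Fact~\ref{fact:bog} and \eqref{eq:L} give
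\[2\ch_2(\cQ_0)\ge-\frac{(c\cdot L)^2}{L^2}\ge-\frac{\varepsilon^2\Gamma}{2\alpha}.\]
With the hypotheses on $\sigma(Y)$ and $d|Y|$, we obtain
\begin{equation}\label{eq:ch2}
2\ch_2(\cQ)\ge\varepsilon^2\Gamma/20 .
\end{equation}

\paragraph{Step 4: degrees of subsheaves.}
We first check that the divisor of the torsion sheaf $\cQ/\cQ_0$ is at most $\varepsilon C_Y+2E[1]$. Its coefficients along the curves $C_j$ were found in Step~3. Let $b$ be a block of depth $\ell$, so that $\Delta_b$ has coefficient $\ell$ in $E[1]$, and fix $i\in b$. The coefficient of $\Delta_b$ in $\Theta_j$ is at most $\min(\ell,\ell_{ij})$. If $b$ lies over a singular place $v$, then \eqref{eq:local} shows that along $\Delta_b$ we have
\[\cQ\subset\cQ_0+\cO\,u^{-\ell}g_i+\cO\,u^{-\ell}\xi_v .\]
If $b$ lies over a nonsingular place, only the two roots of $b$ can contribute. In both cases the coefficient of $\Delta_b$ is at most $2\ell$.

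Let $\cQ'\subset\cQ$ be a saturated, Galois invariant subsheaf. By Galois descent, its generic fiber comes from $F'/F$ for a subspace $F'\supset F$ of $V\otimes\C(X)$. Let $c'$ be the class of $F'$, and let $Y'$ be the set of roots of $Y$ that are invariant for $F'$.

We have $c_1(\cQ'\cap\cQ_0)=c-c'$, and $\cQ'/(\cQ'\cap\cQ_0)$ is a subsheaf of $\cQ/\cQ_0$. This subsheaf is zero at the generic points over $C_j$ when $j\in Y\setminus Y'$. Indeed, $g_j$ does not vanish along $C_j$ modulo $F'$, so the whole length of $\cQ/\cQ_0$ there survives modulo $\cQ'$. By \eqref{eq:P2} and \eqref{eq:L},
\begin{equation}\label{eq:deg}
\deg\cQ'\le\big(c-c'+\varepsilon C_{Y'}+2E[1]\big)\cdot L\le\Big(25+\alpha\frac{|Y'|}{|Y|}\Big)\varepsilon\Gamma-c'\cdot L .
\end{equation}
In particular, $\deg\cQ\le(\alpha+25)\varepsilon\Gamma$.

\paragraph{Step 5: conclusion.}
All Harder-Narasimhan factors of $\cQ$ have nonnegative degree, because $\cQ$ is generically globally generated. Let $\cQ'$ be the term of the filtration made of the factors of slope greater than $\varepsilon\Gamma/40$. It is saturated, and it is Galois invariant because the filtration is unique. By \eqref{eq:L}, \eqref{eq:ch2} and Fact~\ref{fact:bog},
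\[\frac\alpha{10}\,\varepsilon^2\Gamma^2\le2\ch_2(\cQ)\,L^2\le(\deg\cQ')^2+\frac{\alpha+25}{40}\,\varepsilon^2\Gamma^2 .\]
Hence $\deg\cQ'\ge26\varepsilon\Gamma$. Since $c'\cdot L\ge0$, inequality \eqref{eq:deg} now gives $|Y'|\ge|Y|/\alpha$ and $c'\cdot L\le\alpha\varepsilon\Gamma$. By the definition of $L$, the latter implies $c'\cdot P\le\alpha\Gamma/N$ and $c'\cdot H\le|Y|/N$.

Finally, $\cQ'$ has slope greater than $\varepsilon\Gamma/40$ and degree at most $(\alpha+25)\varepsilon\Gamma$. So $\dim F'-\dim F\le40(\alpha+25)\le K_0$. This proves Lemma~\ref{lem:step}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
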